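# On the images of mod ℓ local systems and the geometric realization of linear and unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract**

Geometric families of Galois representations and the rigidity method realize the groups $\mathrm{PSL}(n,\mathbb F_\ell)$ and $\mathrm{PSU}(n,\mathbb F_\ell)$, for fixed $n\ge3$, only under congruence conditions on $\ell$. We prove that restrictions of this kind cannot be removed. For every $n\ge 3$ and $d\ge1$ there is a set of primes $\ell$ of positive density for which $\mathrm{PSL}(n,\mathbb F_\ell)$ is not the group of a three-point cover, rigid or not, over any number field of degree at most $d$. The same holds for $\mathrm{PSU}(n,\mathbb F_\ell)$, for $E_6(\ell)$, for every twisted type, and over any fixed base curve.

The cause is a uniform theorem on images. On a fixed curve, the irreducible mod $\ell$ local systems of given rank and bounded field of moduli are bounded in number independently of $\ell$. Their traces and their duality are governed by a single CM field.

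## 1 Introduction

In this section we recall the problem and fix the terminology. The results are stated in section 2. Sections 3 and 4 contain the tools, sections 5 and 6 the proofs, and section 7 discusses the scope of the results.

### 1.1 Linear and unitary groups from geometry

Dieulefait and Vila [D-V] studied the three-dimensional representations with coefficients in $\mathbb Q(i)$ attached by van Geemen and Top [vG-T] to a one-parameter family of surfaces. For one member of the family they showed that the projective residual image is, outside a set of density $0$, the group $\mathrm{PSL}(3,\mathbb F_\ell)$ if $\ell\equiv1\pmod 4$ and $\mathrm{PSU}(3,\mathbb F_\ell)$ if $\ell\equiv3\pmod4$. The same congruences had appeared in the realizations by rigidity of Thompson [Th1] and Malle [Ma]. To reach other primes, [D-V] proposes families with other imaginary quadratic coefficient fields.

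For some groups no congruence is needed. The groups $G_2(\ell)$, $F_4(\ell)$ and $E_8(\ell)$ are groups of three-point covers over $\mathbb Q$ for every large $\ell$ (see [Th2], [G-L-Y], [Y], [G-M]). One may therefore hope that better families, or better triples of conjugacy classes, will give the linear and unitary groups for all $\ell$. The triples would be allowed to depend on $\ell$ and need not be rigid. We show that this is impossible.

### 1.2 Covers, local systems and their degree

A *curve of type* $(g,r)$ over a number field $k$ is a curve $U=X\smallsetminus B$, where $X$ is smooth, projective and geometrically connected of genus $g$, and $B$ is a reduced divisor of degree $r$. We always assume $r\ge2$.

The group $\Pi=\pi_1(U_{\overline{\mathbb Q}})$ is free profinite of rank $2g+r-1$, and $G_k$ acts on it by outer automorphisms.

**Definition 1.1** *For a finite group $S$, an $S$-cover of $U$ is a continuous surjection $\Pi\to S$, up to conjugation in $S$. A mod $\ell$ local system of rank $n$ is a continuous representation $\Pi\to \mathrm{GL}(n,\overline{\mathbb F}_\ell)$, up to isomorphism. In both cases the field of moduli is the fixed field of the stabilizer in $G_k$, and the degree is the degree of this field over $\mathbb Q$.*

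A regular realization of $S$ over a number field of degree $d$ with three branch points gives an $S$-cover of $\mathbb P^1\smallsetminus\{0,1,\infty\}$ of degree at most $6d$.

**Definition 1.2** *A prime $p$ is good for $U$ if $k$ has a place, unramified over $p$, at which $X$ has a smooth proper model and $B$ extends to a finite étale divisor in that model.*

## 2 Statement of purpose

For an irreducible root system $\Phi$, we write ${}^t\Phi(\ell^a)$ for the finite simple group of type $\Phi$ over $\mathbb F_{\ell^a}$ twisted by a diagram automorphism of order $t\in\{1,2,3\}$. For example, ${}^1A_{n-1}(\ell)=\mathrm{PSL}(n,\mathbb F_\ell)$ and ${}^2A_{n-1}(\ell)=\mathrm{PSU}(n,\mathbb F_\ell)$.

For a CM field $E$, Galois over $\mathbb Q$, let $f_\ell$ be the residue degree of $\ell$ in $E$. Let $c\in\mathrm{Gal}(E/\mathbb Q)$ be complex conjugation, which is central.

**Theorem 2.1** *Given $\Phi,g,r,d$, there is a bound $p_0$ such that for every prime $p>p_0$ there are a Galois CM field $E$ and a bound $\ell_0$ with the following property.*

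*Let $U$ be any curve of type $(g,r)$ for which $p$ is good. Let $\ell>\ell_0$, and suppose that $U$ has a ${}^t\Phi(\ell^a)$-cover of degree at most $d$. Then:*

*(i) $ta$ divides $f_\ell$;*

*(ii) if $t=1$ and $\Phi$ is $A_m$ $(m\ge2)$, $D_{2m+1}$ or $E_6$, then $c$ does not lie in a decomposition group of $\ell$.*

The types in (ii) are those whose Weyl group does not contain $-1$.

**Corollary 2.2** *Fix $n\ge3$ and $d\ge 1$, and consider regular realizations with three branch points over number fields of degree at most $d$.*

*(a) For a set of primes $\ell$ of positive density, no group $\mathrm{PSL}(n,\mathbb F_{\ell^a})$, $a\ge1$, has such a realization. The same holds for the untwisted groups of type $E_6$ or $D_{2m+1}$.*

*(b) For a set of primes $\ell$ of positive density, no group $\mathrm{PSU}(n,\mathbb F_{\ell^a})$, $a\ge1$, has such a realization. The same holds for every twisted type.*

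*(c) For each $\Phi$, the exponents $a$ of the groups ${}^t\Phi(\ell^a)$ which have such a realization are bounded, uniformly for all large $\ell$.*

Allowing more branch points does not help unless they degenerate.

**Corollary 2.3** *Fix $n\ge3$, $r$ and $d$. Let $S_\ell$ denote either always $\mathrm{PSL}(n,\mathbb F_\ell)$ or always $\mathrm{PSU}(n,\mathbb F_\ell)$. There is a bound $p_0$ such that, for every $P$, both of the following hold for a set of primes $\ell$ of positive density.*

*(a) No component of a Hurwitz space of $S_\ell$-covers of $\mathbb P^1$ with at most $r$ branch points both is defined over a field of degree at most $d$ and has degree at most $d$ over the configuration space.*

*(b) In every regular realization of $S_\ell$ over $\mathbb Q$ with at most $r$ branch points, and for every prime $p$ with $p_0<p\le P$, two branch points are congruent modulo a prime above $p$.*

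Part (a) covers the rigidity method and the method of short braid orbits. All these statements follow from a theorem on images.

**Theorem 2.4** *Given $g,r,n,d$ and a prime $p>2d\,n!+1$, there are an integer $M$ and a Galois CM field $E$ with the following property. For every curve $U$ of type $(g,r)$ for which $p$ is good, and every prime $\ell\nmid 2np$:*

*(a) $U$ has at most $M$ irreducible mod $\ell$ local systems $V$ of rank $n$ and degree at most $d$;*

*(b) the traces of every such $V$ lie in $\mathbb F_{\ell^{f_\ell}}$;*

*(c) if $c$ lies in a decomposition group of $\ell$, then the dual of every such $V$ is isomorphic to a Frobenius twist of $V$.*

Here a Frobenius twist is obtained by applying a power of $x\mapsto x^\ell$ to the matrix entries. We do not assume that $V$ comes from geometry, that it lifts to characteristic $0$, or that its local monodromy is bounded.

**Earlier work.** The classical obstruction to regular realizations is Fried's branch cycle argument [F], which sees only the local monodromy. The obstruction here is global, and we know of no earlier result of the kind of Corollary 2.2.

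Litt [Li] proved finiteness theorems for arithmetic $\ell$-adic local systems with $\ell$ fixed. The idea of specializing to characteristic $p$ and then combining de Jong's lifting theorem with Lafforgue's companions was used by de Jong and Esnault [dJ-E] to restrict fundamental groups.

Section 4 is in the line of the good reduction criteria of Raynaud [R] and Obus [O], which concern three-point covers with cyclic Sylow subgroups. Its proof borrows the dilatation groupoid of Abbes and Saito [A-S] and the torsor of Frobenius liftings of Deligne and Illusie [D-I].

## 3 Local systems over a finite field

Let $U_0$ be a smooth, geometrically connected affine curve over a finite field $\mathbb F$ of characteristic $p$, and let $\ell\neq p$. We use the following results.

**Theorem 3.1** (Lafforgue [La, VII.5 and VII.6]) *Let $\mathcal V$ be an irreducible $\overline{\mathbb Q}_\ell$-local system on $U_0$ with determinant of finite order. Its Frobenius traces lie in one number field, and its Frobenius eigenvalues have absolute value $1$ under every complex embedding. For every $\ell'\ne p$ and every embedding of that field in $\overline{\mathbb Q}_{\ell'}$, there is an irreducible $\ell'$-adic local system of the same rank with the same Frobenius polynomials. It is tame if $\mathcal V$ is.*

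**Theorem 3.2** (Deligne, see [E-K, Theorem 1.1]) *Up to twist by characters of $G_{\mathbb F}$, there are only finitely many irreducible tame $\overline{\mathbb Q}_\ell$-local systems of given rank on $U_0$.*

**Theorem 3.3** (de Jong [dJ, Theorem 3.5], Gaitsgory [G]) *Let $\ell\nmid 2np$, and let $\bar\rho:\pi_1(U_0)\to\mathrm{GL}(n,\overline{\mathbb F}_\ell)$ be continuous and geometrically irreducible. Then $\bar\rho$ lifts to a continuous representation over the integers of a finite extension of $\mathbb Q_\ell$, with determinant the Teichmüller lift of $\det\bar\rho$.*

The following consequence is what we need.

**Proposition 3.4** *Given $g,r,n$ and $\mathbb F$, there are $M$ and a Galois CM field $E$ with the following property. Let $U_0/\mathbb F$ be of type $(g,r)$ and let $\ell\nmid2np$. Then the irreducible tame mod $\ell$ local systems of rank $n$ on $U_{0,\overline{\mathbb F}}$ which are fixed by Frobenius satisfy (a), (b) and (c) of Theorem 2.4.*

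*Proof.* There are finitely many curves $U_0$. The conclusions are preserved when $E$ is replaced by a larger Galois CM field, so we may fix $U_0$.

By class field theory, the abelianized tame fundamental group of $U_0$ is the product of $\widehat{\mathbb Z}$ and a finite group. Let $m$ be the order of this finite group.

Let $\mathcal S_\ell$ be the set of irreducible tame $\overline{\mathbb Q}_\ell$-local systems of rank $n$ on $U_0$ whose determinant has order dividing $m$. It is finite by Theorem 3.2. By Theorem 3.1, the Frobenius trace functions of its members form a finite Galois-stable set of $\overline{\mathbb Q}$-valued functions, and this set is independent of $\ell$.

Let $M$ be the cardinality of this set, and let $E$ be the field generated by $i$ and all the values of these functions. Then $E$ is a Galois number field. Every complex conjugation sends the trace of a Frobenius element to the trace of its inverse. Hence all complex conjugations agree on $E$, and $E$ is a CM field.

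Now let $V$ be as in the statement. Since $V$ is irreducible and fixed by Frobenius, it extends to a continuous representation $\bar\rho$ of $\pi_1(U_0)$. After a twist by a character of $G_{\mathbb F}$, we may suppose that $(\det\bar\rho)^m=1$.

Let $\rho$ be the lift given by Theorem 3.3. Wild inertia is a pro-$p$ group which $\rho$ maps into a pro-$\ell$ group, so $\rho$ is tame. Thus $\rho\in\mathcal S_\ell$. Since $\rho$ determines $V$, this proves (a).

Let $\lambda$ be the place of $E$ induced by an embedding in $\overline{\mathbb Q}_\ell$. By the Chebotarev theorem, all traces of $\bar\rho$ lie in the residue field $\mathbb F_\lambda$. This is (b).

Finally, if $c$ fixes $\lambda$, it induces an automorphism $\tau$ of $\mathbb F_\lambda$. We have
$$\operatorname{tr}\bar\rho(\gamma^{-1})=\tau(\operatorname{tr}\bar\rho(\gamma))$$
for Frobenius elements $\gamma$, and hence for all $\gamma$. Irreducible representations over $\overline{\mathbb F}_\ell$ are determined by their traces, so (c) follows. $\square$

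## 4 The action of inertia at an auxiliary prime

We must reduce a local system modulo a fixed prime $p$ even when $p$ divides the order of its image. For instance, if $\ell$ is totally split in a large cyclotomic field, every small prime divides that order.

Put $W=W(\overline{\mathbb F}_p)$, and let $C$ be the completion of an algebraic closure of $W[1/p]$. Normalize the valuation by $v(p)=1$, and put $\nu=1/(p-1)$.

Let $\mathcal X$ be a smooth proper curve over $W$, and let $\mathcal B$ be a union of at least two disjoint sections. Assume that both are defined over a finite unramified extension of $\mathbb Z_p$. Write $X$ for the generic fibre, $X_s$ for the special fibre, and $U$, $U_s$ for the complements of $\mathcal B$ in them.

**Theorem 4.1** *Let $K/W[1/p]$ be an extension of degree $e$, with $p>2e\,n!+1$, and let $\ell\ne p$. Let $V:\pi_1(U_K)\to\mathrm{GL}(n,\overline{\mathbb F}_\ell)$ be continuous. Then the restriction of $V$ to $\pi_1(U_C)$ factors through the specialization map $\pi_1(U_C)\to\pi_1^{\rm tame}(U_s)$.*

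### 4.1 The splitting radius

Let $G$ be a finite group and $Y\to X_C$ an étale $G$-torsor, possibly disconnected. Take an affine open subset of the formal completion of $\mathcal X$ with an étale coordinate $t$, and put $\partial=d/dt$. Let $A$ be the affinoid algebra of the part of $Y$ above it, with its spectral norm. Define
$$R(Y)=\sup\{\rho\le1:\ \|\partial^iy/i!\|\,\rho^i\to0\ \text{ for all }y\in A\}.$$

The spectral norm is attained at the points above the Gauss point of $X_s$. Hence $R(Y)$ is the radius of the largest open disc around a generic point over which $Y$ splits. In particular it does not depend on the chosen open subset or coordinate.

Taylor's formula identifies the fibres of $Y$ at any two points at distance less than $R(Y)$, and this identification is analytic in the two points. This is Dwork's transfer principle.

We also use Bosch's results on formal fibres [B]. For a reduced affinoid, the formal fibres are connected, and each determines the completed local ring of the reduction at the corresponding point. It follows that, for a finite étale cover of the generic fibre of a smooth formal scheme:

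(∗) The closed points of the normalization above a closed point $x$ correspond to the connected components of the cover over the formal fibre $]x[$. The normalization is étale at such a point if and only if the corresponding component maps isomorphically onto $]x[$.

In particular, if $R(Y)=1$, then $Y$ extends to an étale cover of $\mathcal X_{\mathcal O_C}$.

**Lemma 4.2** *Under the hypotheses of Theorem 4.1, suppose that $V$ is a representation of $\pi_1(X_K)$. Let $G$ be its image and $Y\to X_C$ the associated $G$-torsor. Then $R(Y)\ge|p|$.*

**Lemma 4.3** *If an étale $G$-torsor $Y\to X_C$ satisfies $R(Y)\ge|p|$, then $R(Y)=1$.*

We first deduce the theorem from the two lemmas.

*Proof of Theorem 4.1.* Let $\gamma$ generate geometric inertia at a point of $\mathcal B$. The eigenvalues of $V(\gamma)$ are permuted by the cyclotomic action of $G_K$. A root of unity of order divisible by $p$ has at least $(p-1)/e>n$ conjugates under this action. Hence $V(\gamma)$ has order prime to $p$.

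Choose $m$ prime to $p$ and divisible by all these orders. There is a smooth proper abelian cover $\mathcal X'\to\mathcal X$ of exponent $m$, étale outside $\mathcal B$ and with ramification index $m$ along every section of $\mathcal B$. It is defined over a finite unramified extension of $\mathbb Z_p$.

The pullback of $V$ is unramified on all of $X'_K$. By Lemmas 4.2 and 4.3, its geometric torsor extends to an étale cover of $\mathcal X'_{\mathcal O_C}$.

The kernel of the tame specialization map for $U$ lies in the subgroup corresponding to $\mathcal X'$. Its image in $\pi_1(X'_C)$ lies in the kernel of specialization for $\mathcal X'$. It therefore acts trivially on $V$. $\square$

### 4.2 Proof of Lemma 4.2

Let $F_0$ be the completed strict henselization of the function field of $X$ at the generic point of $X_s$. It has uniformizer $p$ and separably closed residue field.

Let $I\subset G$ be the image of the Galois group of $KF_0$, and $P\subset I$ its wild inertia subgroup. Since $n<p$, the representation $V|_P$ is a sum of characters, and so $P$ is abelian.

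The group $I$ permutes these characters. So the centralizer of $P$ in $I$ has index at most $n!$. It is the product of $P$ and a group of order prime to $p$. Its fixed field is
$$F=F_0(p^{1/e'}),\qquad e'\le e\,n!,\qquad p\nmid e'.$$

The extension cut out by $V$ is therefore generated over $F_0$ by constants and by cyclic extensions $L/F$ of $p$-power degree. Taylor series of elements of $F_0$ converge on the open unit disc. It remains to treat one such $L$, say of degree $p^N$.

Put $\zeta=\zeta_{p^N}$ and $F_j=F(\zeta_{p^j})$. Let $\kappa$ be the cyclotomic character of $\mathrm{Gal}(F_N/F)$. By Kummer theory,
$$LF_N=F_N(u^{1/p^N}),\qquad \sigma u\equiv u^{\kappa(\sigma)}\ \text{ modulo $p^N$-th powers.}$$

The field $F_N$ is obtained from $F_0$ by extending constants. So the operators $\partial^i/i!$ have norm at most $1$ on $F_N$ and commute with the Galois group. Put
$$b=\frac{\partial u}{p^Nu}.$$
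Then, for any integer representative of $\kappa(\sigma)$,
$$v(\sigma b-\kappa(\sigma)b)\ge0.\tag{4.1}$$
We claim that
$$v(b)\ge\nu-1.\tag{4.2}$$

Write $b=\sum b_i\zeta^i$, with $b_i\in F_1$ and $0\le i<p^{N-1}$.

An integral element of $F_N$ has coordinates of valuation at least $-\nu$ in this basis. To see this, note that the $\zeta^i$ form an integral basis of $F_0(\zeta)$ over $F_0(\zeta_p)$. Moreover, $F_1$ has a basis over $F_0(\zeta_p)$ consisting of powers of a uniformizer. The valuations of these powers lie in $[0,\nu)$ and are pairwise distinct modulo the value group of $F_0(\zeta)$. So an integral element is a combination of these powers with coefficients in $F_0(\zeta)$ of valuation greater than $-\nu$, and the assertion follows.

• **The coordinates with $i\ne0$.** Let $p^j$ be the exact power of $p$ dividing $i$, and take $\sigma$ with $\kappa(\sigma)=1+p^{N-1-j}$. This $\sigma$ multiplies $\zeta^i$ by a primitive $p$-th root of unity $\eta$, and preserves the $F_1$-span of the other basis vectors.

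By (4.1), we have $v((\eta-\kappa(\sigma))b_i)\ge-\nu$. Since $v(\eta-\kappa(\sigma))=\nu$, we obtain $v(b_i)\ge-2\nu\ge\nu-1$.

• **The coordinate $b_0$.** Every $\sigma$ preserves both $F_1$ and the span of the $\zeta^i$ with $i\neq0$. Hence
$$v(\sigma b_0-\kappa(\sigma)b_0)\ge-\nu.$$
Taking $\kappa(\sigma)=1+p$, with $\sigma=1$ if $N=1$, gives $v(b_0)\ge-1-\nu$.

If $v(b_0)\ge-\nu$, we are done. Otherwise $\sigma b_0/b_0\equiv\kappa(\sigma)$ modulo the maximal ideal, for every $\sigma$. The element $\zeta_p-1$ has the same property. Since $F_1/F$ is totally and tamely ramified, it follows that
$$v(b_0)-\nu\in\tfrac1{e'}\mathbb Z.$$
Now $v(b_0)-\nu\ge-1-2\nu$, and $2\nu<1/e'$ by hypothesis. Therefore $v(b_0)-\nu\ge-1$. This proves (4.2).

The Taylor series of $u^{1/p^N}$ at $t+h$ is
$$u^{1/p^N}\exp\Big(\sum_{i\ge0}\frac{\partial^ib}{i!}\,\frac{h^{i+1}}{i+1}\Big).$$
If $v(h)>1$, then by (4.2) the inner series converges and has valuation greater than $\nu$. So the exponential converges. The cover therefore splits over the generic open disc of radius $|p|$. $\square$

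### 4.3 Proof of Lemma 4.3

Suppose that $|p|\le R(Y)<1$. Let $\mathcal X'$ be the conjugate of $\mathcal X$ by the inverse of the Frobenius automorphism of $W$. Relative Frobenius is then a map $\mathrm{Fr}:X'_s\to X_s$. We will construct an étale $G$-torsor $Y'\to X'_C$ with
$$R(Y')=R(Y)^{1/p}.\tag{4.3}$$

This gives a contradiction. Indeed, iterating the construction produces $G$-torsors with infinitely many different radii. But $\mathcal X$ has only finitely many conjugates, and each has only finitely many $G$-torsors on its geometric generic fibre.

• **A groupoid.** Let $\mathfrak D$ be the formal scheme over $\mathcal O_C$ of pairs of points of $\mathcal X$ which are congruent modulo $p$. Locally it has coordinates $(t,h)$, representing the pair $(t,t+ph)$. It is a smooth groupoid over $\mathcal X$, and its special fibre is the tangent bundle $T$ of $X_s$.

Let $\mathfrak J$ be the normalization of $\mathfrak D$ in the finite étale cover
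$$J=\mathrm{Isom}_G(\mathrm{pr}_1^*Y,\mathrm{pr}_2^*Y)$$
of its generic fibre. Let $\mathfrak J^{\rm et}\subset\mathfrak J$ be the open locus which is étale over $\mathfrak D$.

Let $\delta=(x,\bar h)$ be a closed point of $T$. Choose a lift $h$ of $\bar h$, and let $\theta_h$ be translation by $ph$ on the residue disc $]x[$. The formal fibre $]\delta[$ consists of the pairs $(y,y')$ with $y\in\,]x[$ and $y'$ at distance less than $|p|$ from $\theta_h(y)$.

Since $R(Y)\ge|p|$, Taylor's formula identifies the sections of $J$ over $]\delta[$ with the isomorphisms
$$Y|_{]x[}\simeq\theta_h^*\,Y|_{]x[}.$$
By (∗), these isomorphisms are exactly the points of $\mathfrak J^{\rm et}$ above $\delta$. They include the identity, and they are closed under composition and inversion.

The formal scheme $\mathfrak J^{\rm et}\times_{\mathcal X}\mathfrak J^{\rm et}$ is smooth. So composition in $J$ extends to a morphism from it to $\mathfrak J$. By the preceding paragraph, this morphism takes values in $\mathfrak J^{\rm et}$. The identity and the inverse extend in the same way. Thus $\mathfrak J^{\rm et}$ is a groupoid, étale over $\mathfrak D$.

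Its special fibre is a smooth group scheme over $X_s$, with an étale homomorphism to $T$. Let $\mathcal G$ be the open subgroup scheme formed by the identity components of the fibres.

Each geometric fibre of $\mathcal G$ is a connected group which is étale over $\mathbb G_a$. It is therefore isomorphic to $\mathbb G_a$, and it maps onto $\mathbb G_a$ with kernel killed by $p$. We obtain an exact sequence of abelian étale sheaves
$$0\to\mathcal N\to\mathcal G\to T\to0,\qquad p\,\mathcal N=0,\tag{4.4}$$
which remains exact after pulling back the group schemes by $\mathrm{Fr}$.

• **Gluing.** The local liftings of $\mathrm{Fr}$ modulo $p^2$ form a torsor under $\mathrm{Fr}^*T$.

The $p$-cohomological dimension of a curve over $\overline{\mathbb F}_p$ is at most $1$ [SGA4, Exposé X, §5]. Hence $H^2(X'_s,\mathrm{Fr}^*\mathcal N)=0$. By (4.4), the torsor of liftings is induced from a torsor under $\mathrm{Fr}^*\mathcal G$.

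Choosing local sections of the latter, we obtain:

- an étale covering $\{\mathfrak U_i\}$ of the formal scheme $\mathcal X'$;
- liftings $\varphi_i:\mathfrak U_i\to\mathcal X$ of $\mathrm{Fr}$;
- a cocycle $\gamma_{ij}$ of sections of $\mathrm{Fr}^*\mathcal G$ lifting $(\varphi_j-\varphi_i)/p$.

Since $\mathfrak J^{\rm et}\to\mathfrak D$ is étale, each $\gamma_{ij}$ lifts uniquely to a map $\mathfrak U_{ij}\to\mathfrak J^{\rm et}$ above $(\varphi_i,\varphi_j)$. By uniqueness, these lifts satisfy the cocycle condition.

On generic fibres they are isomorphisms $\varphi_i^*Y\simeq\varphi_j^*Y$. By étale descent and GAGA they define a $G$-torsor $Y'\to X'_C$.

Because $\mathcal G\to T$ is surjective, $Y'$ is isomorphic to $\varphi^*Y$, locally for the étale topology of the special fibre, for *every* local lifting $\varphi$ of $\mathrm{Fr}$.

• **The radius.** We compute on the generic residue disc, where $|t|=1$, using the lifting $\varphi:t\mapsto t^p$. For $\rho>|p|^{\nu}$, this map makes the open disc of radius $\rho$ a connected $\mu_p$-torsor over an open disc of radius $\rho^p$. We have $R(Y)^{1/p}>|p|^\nu$, and hence $R(Y')\ge R(Y)^{1/p}$.

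Suppose that $Y'$ splits over the generic disc of some radius $\rho>R(Y)^{1/p}$. Then, over the disc of radius $\rho^p$, the torsor $Y$ is non-trivial and is trivialized by $\varphi$. It is therefore induced from this $\mu_p$-torsor through an injection $\mu_p\to G$.

The splitting radius of $t^{1/p}$ is $|p|^{p/(p-1)}$. So $R(Y)=|p|^{p/(p-1)}<|p|$, contrary to our assumption. This proves (4.3), and with it the lemma. $\square$

## 5 Determination of the traces

We prove Theorem 2.4. Put $\mathbb F=\mathbb F_{p^{d!}}$, and take $M$ and $E$ from Proposition 3.4.

Let $U$ be a curve for which $p$ is good, and fix a place as in Definition 1.2. We may assume that $[k:\mathbb Q]\le d$. The reduction of $U$ is then a curve $U_0$ of type $(g,r)$ over $\mathbb F$.

Let $V$ be irreducible, of rank $n$ and degree at most $d$. Let $K_0$ be the completion of its field of moduli at a place above the chosen one, so that $[K_0:\mathbb Q_p]\le d$. Let $K$ be the completed maximal unramified extension of $K_0$.

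The class of $V$ is fixed by $G_K$. By Schur's lemma, the obstruction to extending $V$ to $\pi_1(U_K)$ lies in $H^2(G_K,\overline{\mathbb F}_\ell^\times)$. This group vanishes, because $G_K$ has cohomological dimension at most $1$.

Theorem 4.1 therefore applies, with $e\le d$. It shows that $V$ comes from an irreducible tame local system on $U_{0,\overline{\mathbb F}}$.

The tame specialization map is surjective and compatible with the action of $G_{K_0}$ [SGA1, Exposé XIII]. The residue field of $K_0$ is contained in $\mathbb F$. Hence the local system on $U_{0,\overline{\mathbb F}}$ is fixed by the Frobenius of $\mathbb F$, and it has the same image and the same traces as $V$.

Proposition 3.4 now gives (a), (b) and (c). $\square$

## 6 Determination of the groups

### 6.1 From covers to local systems

Let $\mathbf G$ be the simply connected group of type $\Phi$ over $\overline{\mathbb F}_\ell$. Let $\widetilde S\subset\mathbf G$ be the finite group with central quotient $S={}^t\Phi(\ell^a)$. For $\ell\ge5$ the group $\widetilde S$ is perfect, and its centre has order at most some $z=z(\Phi)$.

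Let $\delta$ be the diagram automorphism defining $S$. Choose a fundamental weight $\omega$ whose $\delta$-orbit has $t$ elements. For the types in Theorem 2.1(ii), choose it so that the dual weight $\omega^*$ is different from $\omega$.

These choices can be made so that, for large $\ell$, the dimension $n$ of the simple module $L(\omega)$ depends only on $\Phi$. In type $A_{n-1}$ we take the standard representation.

By Steinberg's restriction theorem [St], the modules $L(\mu)$, for $\mu$ an $\ell^a$-restricted dominant weight, remain irreducible and pairwise non-isomorphic on $\widetilde S$.

Since $\Pi$ is free, an $S$-cover lifts to a homomorphism $\Pi\to\widetilde S$. The lift is surjective because $\widetilde S$ is perfect. There are at most $z^{2g+r-1}$ lifts, and the stabilizer of the cover permutes their conjugacy classes.

Composing a lift with $L(\omega)$, we see that an $S$-cover of degree at most $d$ gives an irreducible local system $V$ of rank $n$ and degree at most
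$$d'=d\,z^{2g+r-1}.$$

Put $p_0=2d'n!+1$. For $p>p_0$, let $E$ be given by Theorem 2.4 for the data $g,r,n,d',p$. Take $\ell_0\ge 2np$ large enough for the preceding discussion to apply.

### 6.2 The exponent and the twisted groups

On $\widetilde S$, the Frobenius twists of $L(\omega)$ are the modules
$$L(\ell^j\delta^i\omega),\qquad 0\le j<a,\quad 0\le i<t.$$
They are pairwise non-isomorphic by Steinberg's theorem. So the orbit of $V$ under Frobenius has exactly $ta$ elements.

By Theorem 2.4(b), the $f_\ell$-th Frobenius twist of $V$ has the same traces as $V$, and is therefore isomorphic to $V$. Hence $ta$ divides $f_\ell$. This is Theorem 2.1(i).

### 6.3 The untwisted groups

Let $t=1$, and suppose that $c$ lies in a decomposition group of $\ell$. By Theorem 2.4(c), there is some $j$ with $0\le j<a$ such that
$$L(\omega^*)\simeq L(\ell^j\omega)\quad\text{on }\widetilde S.$$
Steinberg's theorem then gives $\omega^*=\ell^j\omega$. This is impossible when $\omega^*\ne\omega$, since both are fundamental weights. This proves Theorem 2.1(ii). $\square$

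Remark: For $\mathrm{SL}(n,\mathbb F_{\ell^a})$ with $n\geq3$ the contradiction is elementary. There is a companion matrix $\gamma$ with $\operatorname{tr}\gamma=0$ and $\operatorname{tr}\gamma^{-1}=1$, and no field automorphism sends $0$ to $1$.

### 6.4 Conclusion

*Proof of Corollary 2.2.* Every prime is good for $\mathbb P^1\smallsetminus\{0,1,\infty\}$. Apply Theorem 2.1 with $6d$ in place of $d$.

For (a), take the large primes whose Frobenius in $E$ is $c$. For (b), take the large primes which split totally in $E$. By the Chebotarev theorem, each of these sets has density $1/[E:\mathbb Q]$.

For (c), we have $a\le f_\ell\le[E:\mathbb Q]$. $\square$

*Proof of Corollary 2.3.* Suppose that a component as in (a) exists, with $r'$ branch points, $3\le r'\le r$. Its fibre above $\{1,\dots,r'\}$ contains a point of degree at most $d^2$. This point is an $S_\ell$-cover of the fixed curve $\mathbb P^1\smallsetminus\{1,\dots,r'\}$.

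In (b), if no two branch points are congruent above $p$, then $p$ is good for the complement of the branch locus.

Both parts therefore follow from finitely many applications of Theorem 2.1, with a bound $p_0$ that does not depend on $P$. Let $E$ be the compositum of the resulting fields. Take the large primes with Frobenius $c$ in $E$ in the linear case, and the large totally split primes in the unitary case. $\square$

## 7 On the generality of the previous results

**Other bases.** Theorem 2.1 applies to any fixed curve, after removing some points if necessary. It applies to any fixed smooth quasi-projective variety by restriction to a curve whose fundamental group surjects onto that of the variety.

In particular it applies to the parameter curve of the van Geemen–Top surfaces. No collection of families over that curve, defined over number fields of bounded degree, has geometric projective monodromy $\mathrm{PSL}(3,\mathbb F_\ell)$ for every large $\ell$. This remains true if the collection is infinite.

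**Automorphism groups.** Realizations by rigidity often start from a triple in a group $A$ with $S\subset A\subset\mathrm{Aut}(S)$. For $a=1$ the index $[A:S]$ is bounded in terms of $\Phi$. So the quotient of the cover by $S$ is one of finitely many curves, and we obtain an $S$-cover of it of bounded degree.

Theorem 2.1 therefore excludes such triples too, for a set of primes of positive density. For the same reason it excludes dessins with monodromy group $S$ whose field of moduli has bounded degree, even when the Galois action on $S$ is not required to be inner.

**The role of section 4.** If $p$ does not divide the order of the geometric image, the conclusion of Theorem 4.1 is Grothendieck's specialization theorem. This case already shows that $\mathrm{PSL}(n,\mathbb F_\ell)$ and $\mathrm{PSU}(n,\mathbb F_\ell)$ each fail for a positive density of primes.

Indeed, choose $p$ so that $p-1$ has an odd prime factor $s>n$. Choose $\tau\in\mathrm{Gal}(E(\zeta_p)/\mathbb Q)$ of $s$-power order, whose restriction to $\mathbb Q(\zeta_p)$ has order $s$. If the Frobenius of $\ell$ is $c\tau$ or $\tau$, then $p$ divides the order of neither $\mathrm{SL}(n,\mathbb F_\ell)$ nor $\mathrm{SU}(n,\mathbb F_\ell)$. In the first case $c$ lies in the decomposition group, and in the second $f_\ell$ is odd.

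Section 4 is what makes Theorems 2.1 and 2.4 valid for all large $\ell$ and all exponents $a$.

**What is not proved.** We have not computed the field $E$ in any case. We also do not decide whether $\mathrm{PSL}(3,\mathbb F_\ell)$ and $\mathrm{PSU}(3,\mathbb F_\ell)$ are Galois groups over $\mathbb Q$ for every $\ell$.

Corollary 2.3 says what a regular solution of that problem would require. Either the number of branch points is unbounded, or there are primes $\ell$ for which the branch points collide modulo every prime in an arbitrarily long interval $(p_0,P]$.
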